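\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{{\mathbb R}}
\renewcommand{\S}{{\mathbb S}}
\renewcommand{\L}{\mathrm L}
\renewcommand{\H}{\mathrm H}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\ab}{{\alpha\beta}}
\newcommand{\ka}{\kappa}
\newcommand{\cL}{\mathcal L}
\newcommand{\Lone}{\L^1_{\gamma,3}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ran}{Ran}

\begin{document}
\title[Finite rank Lieb-Thirring inequalities in dimension three]{Optimal finite rank Lieb-Thirring inequalities\\ in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $N$ and all small enough $\gamma>0$, depending on $N$, we find the optimal bound on the $\gamma$-th moment of the first $N$ eigenvalues of a Schr\"odinger operator on $\R^3$. The constant is that of the one bound state problem, as predicted by the Lieb-Thirring conjecture. The same constant governs the semi-classical regime on the sphere $\S^3$. The proof combines a rigidity result for matrix potentials on the sphere with an analysis of the interaction between wells of arbitrary sizes and positions.
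\end{abstract}

\maketitle

\section{Introduction}

Let $V\ge0$ be a potential on $\R^d$ and denote by $\lambda_1\le\lambda_2\le\dots$ the negative eigenvalues of $-\Delta-V$, completed by zeros. This paper is about the optimal constant in the finite rank Lieb-Thirring inequality
\[
\sum_{j=1}^N|\lambda_j|^\gamma\le\L^N_{\gamma,d}\int_{\R^d}V^{\gamma+\frac d2}\,dx\,.
\]
The case $N=1$ goes back to J.~Keller \cite{Keller} and is equivalent to a Gagliardo-Nirenberg-Sobolev inequality. J.~Dolbeault, M.J.~Esteban and A.~Laptev showed in \cite{DEL} that $\L^1_{\gamma,d}$ also describes the first eigenvalue of large potentials on the sphere. As $N\to\infty$, the constants $\L^N_{\gamma,d}$ increase to the Lieb-Thirring constant. The conjecture of E.~Lieb and W.~Thirring \cite{LT} predicts that, for $d=3$ and small $\gamma$, they do not depend on $N$ at all.

The conjecture holds with the semi-classical constant if $\gamma\ge3/2$ \cite{LW}; see \cite{Lift} for progress in high dimensions. Much less is known in the one bound state regime. For $d=1$ it is settled by \cite{HLT,RS,OAI}. For $d=2$, R.~Frank and P.~Ivanisvili \cite{FI} have proved it for small $\gamma$, using the divergence of $\L^1_{\gamma,2}$ as $\gamma\to0$. In the other direction, R.~Frank, D.~Gontier and M.~Lewin \cite{FGL} proved that two wells bind, that is, $\L^2_{\gamma,d}>\L^1_{\gamma,d}$, as soon as $\gamma>\max\{0,2-d/2\}$. Hence the prediction fails for every $\gamma>0$ if $d\ge4$. They leave open whether their condition on $\gamma$ is optimal for $d=2$ and $3$. For $d=3$ the constants stay bounded as $\gamma\to0$, and we know of no $\gamma>0$ for which even $\L^2_{\gamma,3}$ had been identified. Our main result is the following.

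\begin{thm}\label{Thm:Main}
For every $N\ge2$ there exists $\gamma_N>0$ such that
\begin{equation}\label{Main}
\sum_{j=1}^N|\lambda_j(-\Delta-V)|^\gamma\le\Lone\int_{\R^3}V^{\gamma+\frac32}\,dx
\end{equation}
for all $\gamma\in(0,\gamma_N]$ and all nonnegative $V\in\L^{\gamma+3/2}(\R^3)$. In other words, $\L^N_{\gamma,3}=\Lone$. The inequality is strict whenever $\lambda_2<0$.
\end{thm}

Together with \cite{FI} and \cite{FGL}, this shows that the dimensions $d\ge2$ in which finitely many wells do not bind at small exponents are exactly $d=2$ and $d=3$. We stress what is \emph{not} proved. The number $\gamma_N$ comes from a compactness argument, and we do not show that $\inf_N\gamma_N>0$. The conjecture for the sum of all eigenvalues of an arbitrary potential therefore remains open.

Theorem~\ref{Thm:Main} solves Keller's problem for the $N$-th eigenvalue in the same range of exponents. It also extends the semi-classical estimate of \cite[Corollary~2]{DEL} from one eigenvalue to $N$ of them. We write $d\omega$ for the surface measure on $\S^3$ and $d\sigma=d\omega/|\S^3|$.

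\begin{cor}\label{Cor:Main}
Let $N\ge2$ and $\gamma\in(0,\gamma_N]$. On $\R^3$ we have
\[
|\lambda_N(-\Delta-V)|^\gamma\le\frac1N\,\Lone\int_{\R^3}V^{\gamma+\frac32}\,dx\,.
\]
On $\S^3$, for every $\eps>0$ there is a constant $C$ such that, for all $V\ge0$,
\[
\sum_{j=1}^N|\lambda_j(-\Delta-V)|^\gamma\le(1+\eps)\,\Lone\int_{\S^3}V^{\gamma+\frac32}\,d\omega+C\,.
\]
In both statements, $\Lone$ cannot be replaced by a smaller number.
\end{cor}

The proof of Theorem~\ref{Thm:Main} needs the optimal constant and the optimizing sequences in the threshold case $\gamma=0$. The value of this constant is conjectured in \cite{LT,GGM}; see \cite{Schimmer}. As we know of no published proof, we give one. It is carried out on the sphere, for potentials with values in the nonnegative real symmetric $n\times n$ matrices, which we call \emph{matrix potentials}.

\begin{thm}\label{Thm:Threshold}
Let $p\in[3/2,5/3]$ and let $W\in\L^p(\S^3)$ be a matrix potential such that $-\Delta-W$ has at least $N$ eigenvalues in $(-\infty,-3/4]$. Then
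\[
\int_{\S^3}\Tr W^p\,d\sigma\ge N\,(3/4)^p\,.
\]
If $W$ is scalar and $N\ge2$, the inequality is strict.
\end{thm}

For $N=n=1$, this is contained in \cite[Theorem~1]{DEL}. Theorem~\ref{Thm:Threshold} forces a counterexample to \eqref{Main} with small $\gamma$ to split into wells, each carrying one eigenvalue. This alone does not decide \eqref{Main}, since infinitely distant optimal wells give equality. We have to find the sign of their interaction, which can be smaller than any function of $\gamma$, while the wells can be nested and have unrelated sizes.

Several ideas are borrowed. Matrix-valued quantities built from the eigenfunctions are central in \cite{RS}. Recombining the eigenfunctions by means of a topological argument is inspired by \cite{OAI}. Multiplying by the coordinates of the sphere is a device used in \cite{FL}, and our rigidity result is a matrix version of those in \cite{Obata,BVV}. The reduction to an interaction matrix follows the strategy of \cite{FI}. Appendix~\ref{App:Point} adapts \cite[Section~3]{FI} and the majorization argument of \cite{HLT}.

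\medskip The plan is the following. Theorem~\ref{Thm:Threshold} is proved in Section~\ref{Sec:Threshold}. Section~\ref{Sec:Wells} contains the estimate of the interaction, Proposition~\ref{Prop:Wells}. Theorem~\ref{Thm:Main} and Corollary~\ref{Cor:Main} are deduced in Section~\ref{Sec:Proof}. Two computations are postponed to the appendices.

\section{Matrix potentials on the sphere and the threshold case}\label{Sec:Threshold}

In this section $p\in[3/2,5/3]$, $q=2p/(p-1)\in[5,6]$, $\varsigma=1/(p-1)$ and $\|W\|_p^p=\int\Tr W^p\,d\sigma$. The inverse of $\cL=-\Delta+3/4$ has kernel $c\,|x-y|^{-1}$, where $c>0$ and $|x-y|$ is the distance in $\R^4$. Let $\mu_1(W)\ge\mu_2(W)\ge\dots$ be the eigenvalues of the compact operator $K_W=W^{1/2}\cL^{-1}W^{1/2}$. By the Birman-Schwinger principle, the assumption of Theorem~\ref{Thm:Threshold} reads $\mu_N(W)\ge1$.

The eigenvectors of $K_W$ with eigenvalue $\mu>0$ are the functions $W^{1/2}\varphi$, where $\varphi\in\H^1(\S^3,\R^n)$ solves $W\varphi=\mu\,\cL\varphi$. For $W\ne0$, let $E(W)$ be the space of these solutions for $\mu=\mu_1(W)$. By Sobolev's inequality, $\cL^{-1/2}W\cL^{-1/2}$ depends continuously on $W\in\L^{3/2}$ in the operator norm.

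\subsection{Ground states and transposition}

\begin{lem}\label{Lem:Mean}
The map $\varphi\mapsto\int\varphi\,d\sigma$ is injective on $E(W)$.
\end{lem}

\begin{proof}
Suppose that $\varphi\in E(W)\setminus\{0\}$ has mean zero. Then $g=W\varphi=\mu_1\cL\varphi$ is nonzero and has mean zero. Let $f=W^{1/2}\varphi$. From $x\cdot y=1-|x-y|^2/2$ we get
\[
\sum_{i=1}^4\langle x_if,K_W\,x_if\rangle=\mu_1\,\|f\|_2^2-\frac c2\iint g(x)\cdot g(y)\,|x-y|\,d\sigma\,d\sigma\,.
\]
The double integral is negative, because $|x-y|$ is strictly conditionally negative definite. As $\sum_i\|x_if\|_2^2=\|f\|_2^2$, this contradicts $K_W\le\mu_1$.
\end{proof}

\begin{lem}\label{Lem:Transposition}
Assume that $\mu_N(W)\ge1$. There is an $n\times N$ matrix function $u$, whose columns form a basis of the span of the first $N$ eigenfunctions $\varphi$, such that $W'=(u^Tu)^\varsigma$ satisfies
\[
\mu_1(W')=\dots=\mu_N(W')=1\quad\text{and}\quad\|W'\|_p\le\|W\|_p\,.
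\]
If the two norms are equal, then $W=(u\,u^T)^\varsigma$.
\end{lem}

\begin{proof}
Let the columns of $u_0$ be any such basis, and let $\mathcal D$ be the set of nonnegative symmetric $N\times N$ matrices of trace one. For $A\in\mathcal D$, the potential $W_A=(A\,u_0^Tu_0\,A)^\varsigma$ is nonzero and depends continuously on $A$ in $\L^p$. Let $F_A\subset\R^N$ be the space of the means of the elements of $E(W_A)$. Then $F_A\subset\Ran A$, and $\dim F_A=\dim E(W_A)\ge1$ by Lemma~\ref{Lem:Mean}.

If $A_i\to A$, normalized elements of $E(W_{A_i})$ converge, up to a subsequence, to a nonzero element of $E(W_A)$, whose mean is nonzero. Hence any limit of unit vectors of $F_{A_i}$ belongs to $F_A$. It follows that the map
\[
(A,Z)\mapsto\{A'\in\mathcal D:A'\text{ minimizes }\Tr(A'Z)\}\times\{Z'\in\mathcal D:\Ran Z'\subset F_A\}
\]
has a closed graph. Its values are nonempty and convex, so it has a fixed point $(A,Z)$ by Kakutani's theorem. There $\Ran Z\subset F_A\subset\Ran A$, and $\Ran A$ lies in the lowest eigenspace of $Z$. Since $Z\ne0$, the lowest eigenvalue of $Z$ is positive. Thus $F_A=\R^N$, the matrix $A$ is invertible and $\mu_1(W_A)$ has multiplicity $N$.

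Let $u$ be the multiple of $u_0A$ for which $\mu_1(W')=1$. We apply $\cL\ge W'$ to the rows of $u$, then the eigenvalue equations to its columns, and finally H\"older's inequality:
\[
\|W'\|_p^p=\int\Tr(u\,W'u^T)\le\int\Tr(u^T\cL u)\le\int\Tr(W\,u\,u^T)\le\|W\|_p\,\|W'\|_p^{p-1}\,.
\]
The last statement is the equality case in H\"older's inequality.
\end{proof}

\subsection{Optimal potentials and rigidity}

\begin{lem}\label{Lem:Positive}
Assume that $W$ minimizes $\|W\|_p$ among the matrix potentials of all sizes with $\mu_N(W)\ge1$. Then $W'=\Psi^{q-2}$, where $\Psi\in\H^1$ is symmetric, is bounded below by a positive definite matrix and solves $\cL\Psi=\Psi^{q-1}$.
\end{lem}

\begin{proof}
The potential $W'$ is also a minimizer, and $\dim E(W')=N$ by Lemma~\ref{Lem:Mean}. Lemma~\ref{Lem:Transposition} applied to $W'$ gives an $N\times N$ matrix function $v$ whose columns are a basis of $E(W')$, such that $W'=(v\,v^T)^\varsigma$ and such that $W''=(v^Tv)^\varsigma$ has $\mu_1(W'')=1$. Let
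\[
\Psi=(v\,v^T)^{1/2}\,,\quad g=W'v\,,\quad g_1=W'\Psi\,,\quad g_2=W''\,(v^Tv)^{1/2}\,.
\]
By the polar decomposition, $g=g_1^{1/2}O\,g_2^{1/2}$ with $O(x)$ orthogonal. The Cauchy-Schwarz inequality for the trace gives
\[
\Tr\big(g(x)^Tg(y)\big)\le\big(\Tr g_1(x)g_1(y)\big)^{1/2}\,\big(\Tr g_2(x)g_2(y)\big)^{1/2}\,.
\]
Since the kernel of $\cL^{-1}$ is positive, we obtain
\[
\|W'\|_p^p=\langle g,\cL^{-1}g\rangle\le\langle g_1,\cL^{-1}g_1\rangle^{1/2}\,\langle g_2,\cL^{-1}g_2\rangle^{1/2}\,.
\]
Both scalar products on the right are at most $\|W'\|_p^p$, because $K_{W'}\le1$ and $K_{W''}\le1$. Hence equality holds, and the columns of $W'^{1/2}\Psi$ are fixed by $K_{W'}$. This means that $\Phi=\cL^{-1}g_1$ satisfies $W'\Phi=W'\Psi=\cL\Phi$.

The matrix $\int g_1\,d\sigma$ is positive definite. Indeed, a vector of its kernel would be annihilated by $W'$ a.e., so it would be orthogonal to the means of all elements of $E(W')$, and these fill $\R^N$. Thus $\Phi\ge\frac c2\int g_1\,d\sigma>0$. The columns of $\Phi$ are then a basis of $E(W')$, and $v=\Phi B$ with $B$ constant and invertible. Therefore $W'$ is invertible a.e., and $\Psi=\Phi$.
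\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Threshold}]
Let $p>3/2$. By Lemma~\ref{Lem:Transposition}, there is a minimizing sequence of $N\times N$ potentials. As $\H^1$ is compactly embedded in $\L^q$, the function $\mu_N$ is weakly sequentially continuous on $\L^p$, so a minimizer exists. The function $\Psi$ of Lemma~\ref{Lem:Positive} solves a subcritical equation and is uniformly positive, hence it is smooth. By Lemma~\ref{Lem:Rigidity} in Appendix~\ref{App:Rigidity}, it is constant. Thus $W'=\frac34\,\mathrm{Id}$ and the minimum is $N\,(3/4)^p$.

Letting $p\to3/2$ proves the inequality at $p=3/2$ for bounded $W$, and then for all $W$ by approximation. Finally, let $p\ge3/2$ and assume that equality holds for a scalar $W$. Then $W'$ has rank at most one, and it is invertible by Lemma~\ref{Lem:Positive}. Hence $N=1$.
\end{proof}

\subsection{Consequences in the Euclidean space}

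On $\R^3$, let $G_\ka=(-\Delta+\ka^2)^{-1}$, with kernel $e^{-\ka|x-y|}/(4\pi|x-y|)$, and let $K_\ka(V)=V^{1/2}G_\ka V^{1/2}$. We set
\[
U(x)=3^{1/4}\,(1+|x|^2)^{-1/2}\,,\quad c_0=\int_{\R^3}U^6\,dx=(3/4)^{3/2}\,|\S^3|\,.
\]
Then $-\Delta U=U^5$, and the two largest eigenvalues of $K_0(U^4)$ are $1$ and $1/5$. Given points $x_\al$ and radii $r_\al$, we write
\[
U_\al=r_\al^{-1/2}\,U\Big(\frac{\cdot-x_\al}{r_\al}\Big)\,,\quad\ell_\ab=r_\al+r_\beta+|x_\al-x_\beta|\,,\quad t_\ab=\frac{\sqrt{r_\al r_\beta}}{\ell_\ab}\,.
\]

\begin{cor}\label{Cor:Bubbles}
If $K_0(W)$ has $m$ eigenvalues in $[1,\infty)$, then $\int W^{3/2}\,dx\ge m\,c_0$. If a sequence of such scalar potentials satisfies $\int W^{3/2}\,dx\to m\,c_0$, then along a subsequence there are points and radii such that $t_\ab\to0$ for $\al\ne\beta$ and $\|W-\sum_{\al=1}^mU_\al^4\|_{3/2}\to0$.
\end{cor}

\begin{proof}
The inequality is Theorem~\ref{Thm:Threshold} with $p=3/2$, after a stereographic projection. It shows that the $m$-th eigenvalue tends to $1$ along our sequence, so we may normalize it to be $1$. According to \cite[Theorem~7]{FGL}, such an optimizing sequence is, up to a subsequence and an error tending to zero in $\L^{3/2}$, a sum of translated and dilated potentials with $t_\ab\to0$. These potentials are normalized optimizers of the same problem for integers $m_i$ with $\sum_im_i=m$. By Theorem~\ref{Thm:Threshold}, all $m_i$ equal $1$. The optimizers for $m=1$ are the translations and dilations of $U^4$ by \cite{Aubin,Talenti}.
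\end{proof}

\section{Spectral estimates for finitely many wells}\label{Sec:Wells}

We now consider a sequence of exponents $\gamma\to0$ and of potentials $0\le V\in\L^p(\R^3)$, where
\[
p=\tfrac32+\gamma\,,\quad s=2\gamma\,,\quad\ka_j=|\lambda_j(-\Delta-V)|^{1/2}\,.
\]
The index of the sequence is omitted. The symbols $\lesssim$, $\asymp$, $C$ and $c$ refer to positive constants which are uniform along the sequence, and $X\gg Y$ means that $X/Y\to+\infty$. By the Birman-Schwinger principle, the one bound state inequality can be written as
\begin{equation}\label{Keller}
\ka^s\,\|K_\ka(W)\|^p\le\Lone\int W^p\,dx\quad\forall\,\ka>0\,.
\end{equation}
Taking $W=U^4$ and $\ka$ small shows that $\liminf_{\gamma\to0}c_0\,\Lone\ge1$.

Throughout this section we make the following assumption, for a fixed $m\ge1$.

\smallskip\noindent$(\mathrm H_m)$ \emph{We have $\ka_m>0$, and there are $0\le\tau=o(\ka_m^2)$, points $x_\al$ and radii $r_\al$ such that $t_\ab\to0$ for $\al\ne\beta$ and $\|(V-\tau)_+-\sum_{\al=1}^mU_\al^4\|_{3/2}\to0$.}

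\smallskip\noindent Let $b=(\int U^5\,dx)^2/(4\pi c_0)$ and
\[
k_\al=\frac{2\,s}{3\,b\,r_\al}\,,\quad d_\al(x)=r_\al+|x-x_\al|\,,\quad\omega_\al=r_\al^2\,d_\al^{-4}\,e^{-3k_\al|x-x_\al|}\,.
\]
We shall see that $-k_\al^2$ is the best energy for a well of size $r_\al$. Fix $\Lambda>12$. A point $x$ where $V\le\Lambda\max_\beta\omega_\beta$ is assigned to the first index realizing the maximum. Let $V_\al$ be the restriction of $V$ to the points assigned to $\al$, and $R=V-\sum_\al V_\al$. These functions have disjoint supports, $V_\al\le\Lambda\,\omega_\al$, and $R>\Lambda\,\omega_\al$ for every $\al$ wherever $R\ne0$.

\begin{prop}\label{Prop:Wells}
Assume $(\mathrm H_m)$, and that $\ka_jr_\al$ has a limit in $[0,\infty]$ for all $j,\al\le m$. For every $\eps>0$ there exists $\Lambda$ such that $\int V_\al^{3/2}\,dx\to c_0$ for all $\al$ and, far enough along the sequence,
\begin{equation}\label{Wells}
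\sum_{j=1}^m\ka_j^s\le\Lone\Big(\sum_{\al=1}^m\int V_\al^p\,dx+\eps\int R^p\,dx\Big)\,,
\end{equation}
with strict inequality if $m\ge2$.
\end{prop}

The proof takes up the rest of this section. Once $\Lambda$ is chosen, it suffices to prove \eqref{Wells} along a subsequence of any given subsequence. We may thus assume that each ratio which appears below has a limit in $[0,\infty]$. Constants may depend on $\Lambda$, except for $C_0$, $C_1$ and $C_2$.

\subsection{Properties of the wells}

For $\ka\ge0$ we have
\begin{equation}\label{Integral}
\int r_\beta^2\,d_\beta^{-4}\;r_\al\,d_\al^{-2}\,e^{-\ka d_\al}\,dx\lesssim\frac{t_\ab^2}{1+\ka\,r_\beta}\,.
\end{equation}
Indeed, with $\ell=\ell_\ab$, the region $d_\al\ge\ell/2$ contributes $O(t_\ab^2\,e^{-\ka\ell/2})$. Elsewhere $d_\beta\ge\ell/2$, and the contribution is $O(r_\beta^2\,\ell^{-4}\,r_\al\min\{\ell,1/\ka\})$.

\begin{lem}\label{Lem:Decomposition}
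We have $\ka_mr_\al\to0$ and $\|V_\al-U_\al^4\|_{3/2}\to0$. Uniformly for $\ka\ge\ka_m$, both $K_\ka(R)$ and $K_\ka(V)-\sum_\al K_\ka(V_\al)$ tend to zero in norm.
\end{lem}

\begin{proof}
By \eqref{Integral}, the Hilbert-Schmidt norm of $U_\al^2G_\ka U_\beta^2$ is $O(t_\ab)$. By $(\mathrm H_m)$ and Sobolev's inequality, the eigenvalues of $K_{\ka_m}(V)$ are therefore those of $\bigoplus_\al K_{\ka_m}(U_\al^4)$, up to $o(1)$. Each summand has at most one eigenvalue above $1/5$, and it tends to $1$ only if $\ka_mr_\al\to0$. As $K_{\ka_m}(V)$ has $m$ eigenvalues in $[1,\infty)$, the first claim follows.

Rescale so that $x_\al=0$ and $r_\al=1$. Then $\tau\to0$. Locally in measure, $V\to U^4$, $\omega_\al\to(1+|x|)^{-4}\ge U^4/12$ and $\omega_\beta\to0$ for $\beta\ne\al$. Hence $V_\al\to U^4$ in $\L^1\cap\L^{3/2}$ by dominated convergence. Consequently
\[
\int(R-\tau)_+^{3/2}=\int(V-\tau)_+^{3/2}-\sum_\al\int(V_\al-\tau)_+^{3/2}\to0\,,
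\]
so that $\|K_\ka(R)\|\to0$. The last claim follows, since $V_\al\lesssim U_\al^4$.
\end{proof}

Choose reference values $\nu_\al\in[k_\al/2,2k_\al]$. Let $e_\al\ge0$ be the normalized top eigenfunction of $K_{\nu_\al}(V_\al)$. We define $g_\al=V_\al^{1/2}e_\al$, $h_\al^\ka=G_\ka\,g_\al$ and
\begin{gather*}
A_\ab(\ka)=\int g_\beta\,h_\al^\ka\,dx\,,\quad u_\ab(\ka)=\int V_\beta\,(h_\al^\ka)^2\,dx\,,\\
\rho_\al(\ka)=\int R\,(h_\al^\ka)^2\,dx\,,\quad\eta_\al=k_\al^{-s}\int R^p\,dx\,.
\end{gather*}
The first three quantities are nonincreasing in $\ka\ge0$. Moreover, $A_\ab$ is analytic for $\operatorname{Re}\ka>0$, with $|A_\ab(\ka)|\le A_\ab(\operatorname{Re}\ka)$.

\begin{lem}\label{Lem:Estimates}
Let $\al\ne\beta$, $t=t_\ab$ and $\ell=\ell_\ab$.
\begin{enumerate}
\item[(i)] If $\operatorname{Re}\ka\ge0$ and $\ka\,r_\al\to0$, then $A_{\al\al}'(\ka)=-(b+o(1))\,r_\al$. Also $A_{\al\al}(0)\to1$.
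\item[(ii)] For $\ka\ge0$ we have $t^2e^{-2\ka\ell}\lesssim A_\ab(\ka)^2\le u_\ab(\ka)\lesssim t^2$. If $\ka\le\frac32\min\{k_\al,k_\beta\}$, then $u_\ab(\ka)\lesssim t^2e^{-2\ka\ell}$.
\item[(iii)] If $\ka\le2k_\al$ and $0\le\theta\le\min\{3k_\beta,(2-c)\,\ka\}$, then $u_\ab(\ka)\lesssim t^2e^{-\theta\ell}/(1+\ka\,r_\beta)$.
\item[(iv)] With $\delta=C_2\,\Lambda^{-1/2}$, we have $\rho_\al(\ka)\le\delta\,\eta_\al$ for $\ka\ge\frac9{10}k_\al$, and $\rho_\al(\ka_m)\le\delta\,\eta_\al+o(\gamma)$.
\end{enumerate}
\end{lem}

\begin{proof}
Rescale again so that $x_\al=0$ and $r_\al=1$. The kernel of $G_\ka-G_\nu$ is bounded by $|\ka-\nu|/(4\pi)$. Hence $K_{\nu_\al}(V_\al)\to K_0(U^4)$ in norm, and $g_\al$ tends in $\L^1$ to $g_\infty=c_0^{-1/2}U^5$. Since
\[
-4\pi A_{\al\al}'(\ka)=\iint g_\al(x)\,g_\al(y)\,e^{-\ka|x-y|}\,dx\,dy\,,
\]
we get (i).

As $g_\al$ is bounded in $\L^1\cap\L^2$, the function $h_\al^{\nu_\al}$ is uniformly bounded, and the eigenvalue equation gives $g_\al\lesssim\omega_\al$. Thus $f=g_\al\,e^{2k_\al|x|}$ is $O((1+|x|)^{-4})$ and tends to $g_\infty$ in $\L^1$. It follows that $(1+|x|)\,G_0(f-g_\infty)\to0$ uniformly. For $0\le\ka\le2k_\al$ we have $h_\al^\ka\le e^{-\ka|x|}G_0f$. In the original variables this gives
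\begin{equation}\label{Pointwise}
(h_\al^\ka)^2\le C_1\,r_\al\,d_\al^{-2}\,e^{-2\ka|x-x_\al|}\quad\text{for}\quad0\le\ka\le2k_\al\,,
\end{equation}
where $C_1$ is a numerical constant.

The upper bounds on $u_\ab$ in (ii) and (iii) follow from \eqref{Integral}, \eqref{Pointwise} and the triangle inequality in the exponents. The bound $A_\ab^2\le u_\ab$ is the Cauchy-Schwarz inequality. For the lower bound, restrict the double integral defining $A_\ab$ to $B(x_\al,r_\al)\times B(x_\beta,r_\beta)$.

To prove (iv), let $z=k_\al|x-x_\al|$. As $\gamma^\gamma\to1$, we have $\omega_\al^\gamma\ge\frac12\,k_\al^s\,e^{-z/10}$ for small $\gamma$. Wherever $R\ne0$, we thus have
\[
R^{p-1}\ge\Lambda^{1/2}\,\omega_\al^{1/2+\gamma}\ge\tfrac12\,\Lambda^{1/2}\,k_\al^s\,r_\al\,d_\al^{-2}\,e^{-8z/5}\,.
\]
By \eqref{Pointwise}, the inequality $R\,(h_\al^\ka)^2\le\delta\,k_\al^{-s}R^p$ holds everywhere if $\ka\ge\frac9{10}k_\al$, and it holds on $\{z\le1\}$ for every $\ka\ge0$. Let $\chi$ be a cut-off function which vanishes on $\{z\le1/2\}$ and equals $1$ on $\{z\ge1\}$, with $|\nabla\chi|\lesssim k_\al$. For $h=h_\al^{\ka_m}$,
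\[
\int\big(|\nabla(\chi h)|^2+\ka_m^2\,\chi^2h^2\big)\,dx=\int\big(\chi^2g_\al\,h+|\nabla\chi|^2h^2\big)\,dx\lesssim k_\al r_\al\lesssim\gamma\,.
\]
Hence $\int R\,\chi^2h^2\,dx\lesssim\gamma\,\|K_{\ka_m}(R)\|=o(\gamma)$.
\end{proof}

\subsection{Reduction to a matrix}

Let $\mathsf n(M)$ be the number of nonnegative eigenvalues of a symmetric matrix $M$, and $\mathcal P_j=\{\al:\ka_jr_\al\to0\}$.

\begin{lem}\label{Lem:Matrix}
For $j\le m$ and $\ka=\ka_j$ we have $\mathsf n(M)\ge j$, where $M$ is the matrix indexed by $\mathcal P_j$ with entries $M_\ab=A_\ab(\ka)$ for $\al\ne\beta$ and
\[
M_{\al\al}=A_{\al\al}(\ka)-1+C_0\,\rho_\al(\ka)+C\,r_\al^2\,(\ka-\nu_\al)^2+C\sum_{\beta\ne\al}u_\ab(\ka)\,.
\]
The sum runs over all wells, and $C_0$ depends only on $m$ and on the limits of the $\ka_ir_\al$.
\end{lem}

\begin{proof}
The operator $K=K_\ka(V)$ has at least $j$ eigenvalues in $[1,\infty)$. Let $\Pi$ be the projection onto the span of the orthonormal functions $e_\al$, $\al\in\mathcal P_j$. By Lemma~\ref{Lem:Decomposition}, $\Pi^\perp K\Pi^\perp\le1-c$, where $c>0$ depends only on the limits of the $\ka\,r_\al$. With $T=\Pi^\perp K\Pi$, we obtain
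\[
K-1\le\Pi\,(K-1)\,\Pi+\tfrac2c\,T^*T-\tfrac c2\,\Pi^\perp\,,\quad T^*T\le m\diag\big(\|Te_\al\|^2\big)\,.
\]
Finally, since $K_{\nu_\al}(V_\al)\,e_\al$ is a multiple of $e_\al$,
\[
\|Te_\al\|^2\le\int V_\al\,(h_\al^\ka-h_\al^{\nu_\al})^2\,dx+\sum_{\beta\ne\al}u_\ab(\ka)+\rho_\al(\ka)\,,
\]
and the integral is $O(r_\al^2\,(\ka-\nu_\al)^2)$.
\end{proof}

We now fix $\Lambda$ so large that $3\,m\,C_0\,\delta\le\eps\,\Lone$ for small $\gamma$, and define
\[
B_\al=\Lone\int V_\al^p\,dx+3\,C_0\,\delta\int R^p\,dx\,.
\]
Our goal is to prove that $\sum_\al(B_\al-\ka_\al^s)\ge0$, with strict inequality if $m\ge2$.

\subsection{A first estimate of the eigenvalues}

Until Section~\ref{Sec:Weak} we take $\nu_\al=k_\al$. With $C$ large, let
\[
\xi_\al=A_{\al\al}(0)-1+C_0\,\rho_\al(\ka_m)+C\,\gamma^2+C\sum_{\beta\ne\al}t_\ab^2\,,\quad a_\al=\frac{\xi_\al}{b\,r_\al}\,.
\]
Then $\xi_\al\to0$ and, by Lemma~\ref{Lem:Estimates},
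\begin{equation}\label{Diagonal}
M_{\al\al}\le\xi_\al-(b+o(1))\,\ka\,r_\al\,.
\end{equation}
For $j=m$, the matrix $M$ is nonnegative. Hence $\xi_\al\gtrsim\ka_mr_\al$ and $A_\ab(\ka_m)^2\le\xi_\al\xi_\beta$. We use the first fact if $\ka_m\ell_\ab\ge1$ and the second one otherwise, and get
\begin{equation}\label{Coupling}
t_\ab^2\lesssim\xi_\al\,\xi_\beta\,,\quad\text{that is,}\quad q_\ab:=\frac1{a_\al\,a_\beta\,\ell_\ab^2}\lesssim1\,.
\end{equation}
Label the wells so that $a_1\ge\dots\ge a_m$. By \eqref{Diagonal} and \eqref{Coupling}, $M\le\diag(C\xi_\al-b\,\ka\,r_\al/2)$. Lemma~\ref{Lem:Matrix} then yields
\begin{equation}\label{Crude}
\ka_j\lesssim a_j\quad\text{for all }j\le m\,.
\end{equation}

By \eqref{Coupling}, $A_{\al\al}(k_\al)-1=\xi_\al-b\,k_\al r_\al-C_0\,\rho_\al(\ka_m)+o(\xi_\al+\gamma)$. We apply \eqref{Keller} to $V_\al$ with $\ka=k_\al$, and use $\mu^p\ge1+p\,(\mu-1)$ and Lemma~\ref{Lem:Estimates}~(iv). With $y_\al=a_\al/k_\al$, the result is
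\begin{equation}\label{Budget}
B_\al-a_\al^s\ge k_\al^s\,\big[s\,(y_\al-1)-(y_\al^s-1)+C_0\,\delta\,\eta_\al-o(s)\,(1+y_\al)\big]\,.
\end{equation}
If $y_\al\asymp1$, the bracket equals $s\,(y_\al-1-\log y_\al+o(1))+C_0\,\delta\,\eta_\al$. If $y_\al\to0$, it is $\gg s$. The same holds if $y_\al\to\infty$, since then $y_\al=o(1/\gamma)$ and $y_\al^s\to1$.

We say that $\al$ is \emph{regular} if $\ka_\al\asymp a_\al\asymp k_\al$ and $\eta_\al\lesssim\gamma$. By \eqref{Crude} and \eqref{Budget},
\begin{equation}\label{Irregular}
B_\al-\ka_\al^s\ge-C\,s\,a_\al^s\ \text{ for all }\al\,,\qquad B_\al-\ka_\al^s\gg s\,a_\al^s\ \text{ if $\al$ is not regular}\,.
\end{equation}

The following elimination will be used twice. Let $I$ be a set of consecutive indices with comparable $a_\al$. Let $D$ and $S$ be the sets of the indices which precede and follow $I$, that is, the deeper and the shallower wells. Assume that all indices of $D\cup I$ are regular, so that $\xi_\al\asymp\gamma$ for them. Let $\ka=\ka_j$ with $j\in I$, and assume that
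\begin{equation}\label{Shallow}
M|_{S\cap\mathcal P_j}\le-c\,\ka\diag(r_\beta)\,.
\end{equation}
The Schur complement of this submatrix is bounded above by $M|_{D\cup I}$ plus a diagonal matrix with entries $C\sum_{\beta\in S}u_\ab/(\ka\,r_\beta)$. By \eqref{Coupling}, the restriction of this sum to $D$ is at most $C\gamma\,\mathrm{Id}$. We replace it by $C\gamma\,\mathrm{Id}$ and take a second Schur complement. We find that $\mathsf n(M^I)\ge j-|D|$, where for $\al,\al'\in I$
\begin{equation}\label{Reduced}
M^I_{\al\al'}=M_{\al\al'}+C\,\delta_{\al\al'}\sum_{\beta\in S}\frac{u_\ab(\ka)}{\ka\,r_\beta}-\frac c\gamma\sum_{\beta\in D}A_\ab(\ka)\,A_{\al'\beta}(\ka)\,.
\end{equation}

\subsection{Strong interactions}

A \emph{block} is a maximal set of indices with comparable $a_\al$. Let $J$ be a block such that all indices of $J$ and of the preceding blocks are regular. Let $a$ be one of the $a_\al$, $\al\in J$. We apply the elimination with $I=J$. Since $a_\beta=o(a)$ for $\beta\in S$, condition \eqref{Shallow} follows from \eqref{Diagonal} and \eqref{Coupling}, and the sum over $S$ in \eqref{Reduced} is $o(\gamma)$.

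For indices in $J$, let $\hat a_\al$, $\hat\ka_j$ and $\hat\ell_{\al\al'}$ be the limits of $a_\al/a$, $\ka_j/a$ and $a\,\ell_{\al\al'}$. By \eqref{Coupling}, $\hat\ell_{\al\al'}\in(0,\infty]$. As $a\,r_\al\to0$, the finite $\hat\ell_{\al\al'}$ are distances between points of $\R^3$. We divide $M^J_{\al\al'}$ by $b\,a\sqrt{r_\al r_{\al'}}$ and pass to the limit.

For $\al\ne\al'$, the term $A_{\al\al'}(\ka_j)$ gives $e^{-\hat\ka_j\hat\ell_{\al\al'}}/\hat\ell_{\al\al'}$. This follows from the convergence and the pointwise bound of the rescaled $g_\al$, and from Lemma~\ref{Lem:Estimates}~(ii) if $\hat\ell_{\al\al'}=\infty$.

An index $\beta\in D$ gives a term $-v_\al v_{\al'}$ with $q_\ab\,e^{-2\ka\ell_\ab}\lesssim v_\al^2\lesssim q_\ab$. If $q_\ab$ does not tend to zero, then $a\,\ell_\ab\to0$, because $a_\beta\gg a$. For a given $\beta$, this happens for at most one $\al\in J$, so the limit of this term is diagonal.

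Thus $\mathsf n(\widehat M(\hat\ka_j))\ge j-|D|$ for every $j\in J$, where
\[
\widehat M_{\al\al}(\ka)=\hat a_\al-c\sum_{\beta\in D}\lim q_\ab-\ka\,,\quad\widehat M_{\al\al'}(\ka)=\frac{e^{-\ka\hat\ell_{\al\al'}}}{\hat\ell_{\al\al'}}\quad(\al\ne\al')\,.
\]
Lemma~\ref{Lem:Point} in Appendix~\ref{App:Point} gives $\prod_J\hat\ka_j\le\prod_J\hat a_\al$. In case of equality, $\hat\ka_\al=\hat a_\al$ and $q_\ab\to0$ for all $\al\in J$ and $\beta\in(D\cup J)\setminus\{\al\}$. Combining this with \eqref{Budget}, we get
\begin{equation}\label{Strong}
\sum_{\al\in J}(B_\al-\ka_\al^s)\ge s\,a^s\,\big(\Theta_J+o(1)\big)\,,
\end{equation}
where
\[
\Theta_J=\sum_{\al\in J}\lim\Big(\log\frac{a_\al}{\ka_\al}+y_\al-1-\log y_\al+\frac{C_0\,\delta\,\eta_\al}s\Big)\ge0\,.
\]
We call such a block \emph{free} if $\Theta_J=0$. In that case, for $\al\in J$ and $\beta\in(D\cup J)\setminus\{\al\}$,
\begin{equation}\label{Free}
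\ka_\al/a_\al\to1\,,\quad a_\al/k_\al\to1\,,\quad\eta_\al=o(\gamma)\,,\quad q_\ab\to0\,.
\end{equation}

Let $m_0\in\{0,\dots,m\}$ be the largest integer such that $\{1,\dots,m_0\}$ is a union of free blocks. We use \eqref{Irregular} from the first block containing an index which is not regular, and \eqref{Strong} before that block. This gives
\begin{equation}\label{Tail}
\sum_{\al>m_0}(B_\al-\ka_\al^s)\ge c\,s\,a_{m_0+1}^s\quad\text{if }m_0<m\,.
\end{equation}

\subsection{Weak interactions}\label{Sec:Weak}

It remains to treat the indices $\al\le m_0$, for which an error $o(s\,a_\al^s)$ is not acceptable. For such an index and $\ka\asymp k_\al$, the spectral gap of $K_\ka(V_\al)$ and \eqref{Free} give
\[
\|K_\ka(V_\al)\|=A_{\al\al}(\ka)+O(\gamma^2)=1+b\,r_\al\,(a_\al-\ka)+o(\gamma)\,.
\]
We may therefore change the reference value to a number $\nu_\al=(1+o(1))\,a_\al$ such that $\|K_{\nu_\al}(V_\al)\|=1$. From now on
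\begin{equation}\label{Exact}
A_{\al\al}(\nu_\al)=1\quad\text{and}\quad\nu_\al^s\le\Lone\int V_\al^p\,dx\quad\text{for }\al\le m_0\,.
\end{equation}
We keep the numbers $\xi_\al$ and $a_\al$. Lemmas~\ref{Lem:Estimates} and~\ref{Lem:Matrix} still apply. For $\al\le m_0$, the bound \eqref{Diagonal} now holds up to an error $o(\gamma)$.

Split $\{1,\dots,m_0\}$ into \emph{classes}, two indices being in the same class if $a_\al/a_\beta\to1$. Fix a class $I$, and let $a=a_I$ be one of its $a_\al$. Condition \eqref{Shallow} holds. Indeed, $\lim a_\beta/a<1$ for $\beta\in S$, and $t_{\beta\beta'}^2=o(a^2r_\beta r_{\beta'})$ for distinct $\beta,\beta'\in S$, by \eqref{Coupling} or by \eqref{Free}.

\smallskip\noindent\emph{An analytic upper bound.} For $\beta\in S$, let $\theta_\beta=(2+c')\,a_\beta$ if $\beta\le m_0$ and $\theta_\beta=0$ otherwise. If $c'>0$ is small enough, Lemma~\ref{Lem:Estimates}~(iii) applies at $\ka=\ka_j$, $j\in I$. All terms of $M^I_{\al\al}$ which involve $S$ are then bounded by $C\,r_\al\,a\,\sigma_\al$, where
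\[
\sigma_\al=\sum_{\beta\in S}\frac{a_\beta}{a_\al}\,q_\ab\,e^{-\theta_\beta\ell_\ab}\to0\,.
\]
By Lemma~\ref{Lem:Estimates}~(ii) and~(iv), $M^I\le\diag(f_\al(\ka_j))+P(\ka_j)$, where
\begin{align*}
f_\al(\ka)&=A_{\al\al}(\ka)-1+C\,r_\al^2\,(\ka-\nu_\al)^2+C_0\,\delta\,\eta_\al+C\,r_\al\,a\,\sigma_\al\,,\\
P_{\al\al}(\ka)&=C\sum_{\beta\in(D\cup I)\setminus\{\al\}}t_\ab^2\,e^{-2\ka\ell_\ab}-\frac c\gamma\sum_{\beta\in D}A_\ab(\ka)^2\,,\\
P_{\al\al'}(\ka)&=A_{\al\al'}(\ka)-\frac c\gamma\sum_{\beta\in D}A_\ab(\ka)\,A_{\al'\beta}(\ka)\quad(\al\ne\al')\,.
\end{align*}
These functions are analytic on $|\ka-a|\le a/2$. On this disc, $f_\al'=-(b+o(1))\,r_\al$. Hence $f_\al(\ka)=-\zeta_\al(\ka)\,(\ka-z_\al)$ with $\zeta_\al=(b+o(1))\,r_\al$ and, by \eqref{Exact},
\[
z_\al=\nu_\al+(1+o(1))\,\frac{C_0\,\delta\,\eta_\al+C\,r_\al\,a\,\sigma_\al}{b\,r_\al}=(1+o(1))\,a\,.
\]
Since $\ka\mapsto\ka^s$ is concave and $s/(b\,r_\al\nu_\al)\to3/2$, we deduce from \eqref{Exact} that
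\begin{equation}\label{Zeros}
z_\al^s\le B_\al+C\,s\,a^s\sigma_\al\,.
\end{equation}

\smallskip\noindent\emph{The sign of the interaction.} For $\al\in I$ and $\beta\in(D\cup I)\setminus\{\al\}$, let
\[
\mathsf g_\ab=q_\ab\,e^{-2z_\al\ell_\ab}\,.
\]
Let $\mathsf g=\mathsf g_I$ be the largest of these numbers, with $\mathsf g=0$ if there is none. By \eqref{Free}, $\mathsf g\to0$. On the circle $\mathcal C=\{|\ka-a|=a/10\}$ we have $\operatorname{Re}\ka\ge\frac56\,z_\al$, so that $q_\ab\,|e^{-2\ka\ell_\ab}|\lesssim\mathsf g^{5/6}$. Moreover $|f_\al|\asymp\gamma$ on $\mathcal C$. By Lemma~\ref{Lem:Estimates}~(ii), the terms $A_{\al\al'}$ in $P$ are $O(\gamma\,\mathsf g^{5/12})$ on $\mathcal C$, and all other terms are $O(\gamma\,\mathsf g^{5/6})$. Therefore, on $\mathcal C$,
\begin{equation}\label{LogDet}
\log\frac{\det(\diag(f_\al)+P)}{\prod_\al f_\al}=\sum_\al\frac{P_{\al\al}}{f_\al}-\sum_{\al<\al'}\frac{A_{\al\al'}^2}{f_\al\,f_{\al'}}+O(\mathsf g^{5/4})\,.
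\end{equation}
In particular, the determinant has $|I|$ zeros inside $\mathcal C$.

By Cauchy's estimates, $\diag(f_\al)+P$ has a negative definite derivative on the real interval $|\ka-a|\le a/20$. It is positive at the left end and negative at the right end. So the zeros are real, say $\tilde\ka_1\ge\dots\ge\tilde\ka_{|I|}$, and $\ka_j\le\tilde\ka_{j-|D|}$ for $j\in I$. We multiply \eqref{LogDet} by $-s\,\ka^{s-1}/(2\pi i)$ and integrate over $\mathcal C$. The argument principle and the residue theorem give
\[
\sum_i\tilde\ka_i^s-\sum_\al z_\al^s=\sum_\al s\,z_\al^{s-1}\,\frac{P_{\al\al}(z_\al)}{\zeta_\al(z_\al)}+\sum_{\al<\al'}\frac{F_{\al\al'}(z_\al)-F_{\al\al'}(z_{\al'})}{z_\al-z_{\al'}}+O(s\,a^s\mathsf g^{5/4})\,.
\]
Here $F_{\al\al'}=s\,\ka^{s-1}A_{\al\al'}^2/(\zeta_\al\zeta_{\al'})$, and the quotient is a derivative if $z_\al=z_{\al'}$.

By the lower bound in Lemma~\ref{Lem:Estimates}~(ii), the term of index $\al$ in the first sum is at most $s\,a^s\,(C\gamma\,\mathsf g-c\sum_{\beta\in D}\mathsf g_\ab)$. In the second sum, $A_{\al\al'}$ is positive and decreasing, and $\zeta_\al'/\zeta_\al=o(1/a)$ by Cauchy's estimates. Thus $(\log F_{\al\al'})'\le-1/(2a)$ between $z_\al$ and $z_{\al'}$, and the quotient is at most
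\[
-\frac ca\,F_{\al\al'}(\min\{z_\al,z_{\al'}\})\le-c\,s\,a^s\max\{\mathsf g_{\al\al'},\mathsf g_{\al'\al}\}\,.
\]
Together with \eqref{Zeros}, this proves that
\begin{equation}\label{Class}
\sum_{\al\in I}(B_\al-\ka_\al^s)\ge c\,s\,a_I^s\,\mathsf g_I-C\,s\sum_{\al\in I}a_\al^s\,\sigma_\al\,.
\end{equation}

\smallskip\noindent\emph{Summation.} We add \eqref{Tail} and the inequalities \eqref{Class} for all classes. Each error term has the form
\[
C\,s\,a_\beta^s\,(a_\beta/a_\al)^{1-s}\,q_\ab\,e^{-\theta_\beta\ell_\ab}\,,
\]
where $\al\le m_0$ and $\beta$ comes after the class of $\al$.

If $\beta>m_0$, then $a_\beta/a_\al\to0$. The term is $o(s\,a_{m_0+1}^s)$ and is absorbed by \eqref{Tail}.

If $\beta$ belongs to a class $I'$, the term is at most
\[
C\,s\,a_{I'}^s\,\mathsf g_{I'}\,(a_\beta/a_\al)^{1-s}\,e^{-c'a_\beta\ell_\ab/2}\,.
\]
Either $a_\beta/a_\al\to0$, or $\al$ and $\beta$ lie in the same free block and $a_\beta\ell_\ab\to\infty$. In both cases the term is absorbed by the gain in \eqref{Class} for $I'$.

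Hence $\sum_\al(B_\al-\ka_\al^s)\ge0$. If $m\ge2$, then either $m_0<m$ or some $\mathsf g_I$ is positive, and the inequality is strict. Proposition~\ref{Prop:Wells} is proved.\qed

\section{Spectral estimates on the Euclidean space and on the sphere}\label{Sec:Proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
If $\lambda_2=0$, then \eqref{Main} is the one bound state inequality. So if the theorem fails, then after decreasing $N\ge2$ if necessary, there are sequences $\gamma\to0$ and $V$ with
\begin{equation}\label{Counter}
\ka_N>0\quad\text{and}\quad\sum_{j=1}^N\ka_j^s\ge\Lone\int V^p\,dx\,.
\end{equation}
We claim that $(\mathrm H_N)$ holds along a subsequence. Proposition~\ref{Prop:Wells} with $\eps=1$ then contradicts \eqref{Counter}. The numbers $\ka_j^s$ need not be comparable, so we extract the wells in several steps.

Assume that $m=0$, or that $(\mathrm H_m)$ holds for some $m<N$. Let $w=\ka_{m+1}^s$. Pass to a subsequence along which Proposition~\ref{Prop:Wells} applies (if $m\ge1$) and $\ka_j^s/w\to\vartheta_j\in[0,1]$ for $m<j\le N$. Let $m'>m$ be the last index with $\vartheta_{m'}>0$. It suffices to prove $(\mathrm H_{m'})$ along a subsequence.

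Let $\eps\in(0,1)$. By \eqref{Wells} and \eqref{Counter}, with $R=V$ if $m=0$,
\[
(1-\eps)\,\Lone\int R^p\,dx\le\sum_{j=m+1}^N\ka_j^s\,.
\]
For $t>0$, define $\tau_t=(t\,w)^{1/\gamma}$ and
\[
Z(t)=\frac1{c_0}\int(V-\tau_t)_+^{3/2}\,dx\,,\quad Y(t)=\frac1{c_0}\int(R-\tau_t)_+^{3/2}\,dx\,.
\]
Then $Z(t)\le m+Y(t)+o(1)$ uniformly in $t$. Since $(R-\tau_t)_+^{3/2}\le R^{3/2}\,\mathbf 1_{\{R^\gamma>tw\}}$, we have
\[
\int_0^1Y(t)\,dt\le\frac1{c_0\,w}\int R^p\,dx\le\frac1{1-\eps}\sum_{j>m}\vartheta_j+o(1)\,.
\]
On the other hand, $-\Delta-(V-\tau_t)_+\le-\Delta-V+\tau_t$. By Corollary~\ref{Cor:Bubbles}, $Z(t)$ is at least the number of $j$ with $\ka_j^s>t\,w$. Hence, uniformly for $t<1$,
\[
Y(t)\ge\#\{m<j\le N:\ka_j^s>t\,w\}-o(1)\,.
\]
Let $t_0=\vartheta_{m'}/2$. We use the last bound on $(t_0,1)$ and the monotonicity of $Y$ on $(0,t_0)$, and find that
\[
t_0\,\big(Y(t_0)-(m'-m)\big)\le\frac\eps{1-\eps}\sum_{j>m}\vartheta_j+o(1)\,.
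\]
Since $Z$ does not depend on $\eps$, we conclude that $Z(t_0)\to m'$. Moreover, $\tau_{t_0}=o(\ka_{m'}^2)$. Corollary~\ref{Cor:Bubbles} applied to $(V-\tau_{t_0})_+$ gives $(\mathrm H_{m'})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Main}]
The first inequality follows from \eqref{Main}. Its optimality is seen by sending $N$ copies of an optimal potential for $\Lone$ infinitely far from each other.

On the sphere, fix $\eps>0$ and a triangulation whose cells have diameter less than $\eps$. Choose smooth functions $\chi_i$ with $\sum_i\chi_i^2=1$, supported in neighborhoods $\Omega_i$ of the cells such that $\sum_i\sigma(\Omega_i)\le1+\eps$ and $\operatorname{diam}\Omega_i\le2\eps$. By averaging over rotations, we can rotate this family so that
\[
\sum_i\int_{\Omega_i}V^p\,d\omega\le(1+\eps)\int_{\S^3}V^p\,d\omega\,.
\]
By the IMS localization formula, the eigenvalues of $-\Delta-V$ are bounded below by those of the direct sum of the Dirichlet operators on the $\Omega_i$, minus a constant which depends only on $\eps$. In normal coordinates, the metric on $\Omega_i$ is Euclidean up to a factor $1+O(\eps)$. We place disjoint copies of these coordinate domains in $\R^3$, drop the Dirichlet conditions and apply \eqref{Main}. This gives the second inequality, with $O(\eps)$ in place of $\eps$. The constant is already optimal for the first eigenvalue, by \cite[Theorem~1]{DEL}.
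\end{proof}

\appendix
\section{A rigidity result for matrix-valued functions}\label{App:Rigidity}

\begin{lem}\label{Lem:Rigidity}
Let $5\le q<6$. Every smooth, symmetric, positive definite solution of $-\Delta\Psi+\frac34\Psi=\Psi^{q-1}$ on $\S^3$ is constant.
\end{lem}

\begin{proof}
In an orthonormal frame, let
\[
a_i=\Psi^{-1/2}(\nabla_i\Psi)\Psi^{-1/2}\,,\quad h_{ij}=\Psi^{-1/2}(\nabla_i\nabla_j\Psi)\Psi^{-1/2}\,.
\]
Repeated indices are summed. Write $h=h_{ii}$, $[M]=\int\Tr M\,d\sigma$, $T_1=[a_ia_ia_ja_j]$ and $T_2=[a_ia_ja_ia_j]$. Note that $T_1-T_2=\frac12\sum_{i,j}\int|a_ia_j-a_ja_i|^2\,d\sigma\ge0$.

We integrate the divergences of the vector fields $\Tr(h_{ij}a_j-h\,a_i)$ and $\Tr(a_ia_ja_j)$. The Ricci curvature is $2$, so we get
\begin{gather*}
[h_{ij}h_{ij}]-[h^2]-2\,[h_{ij}a_ia_j]+2\,[h\,a_ia_i]+2\,[a_ia_i]=0\,,\\
[h\,a_ia_i]+2\,[h_{ij}a_ia_j]=2\,T_1+T_2\,.
\end{gather*}
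For the symmetric matrices $Z_{ij}=h_{ij}-\frac32\,(a_ia_j+a_ja_i)$, these identities yield
\[
0\le[Z_{ij}Z_{ij}]-\tfrac13\,[Z_{ii}Z_{jj}]=\tfrac23\,[h^2]+2\,[h\,a_ia_i]-2\,[a_ia_i]-\tfrac52\,(T_1-T_2)\,.
\]
The equation says that $h=\frac34-\Psi^{q-2}$. An integration by parts gives
\[
[h^2]=\big[(\tfrac34\,\Psi^{-1}-\Psi^{q-3})\,\Delta\Psi\big]=\tfrac34\,[a_ia_i]+[\nabla_i(\Psi^{q-3})\,\nabla_i\Psi]\,.
\]
The terms $[a_ia_i]$ cancel, and we are left with
\[
3\,[\Psi^{q-2}a_ia_i]\le[\nabla_i(\Psi^{q-3})\,\nabla_i\Psi]\,.
\]
For $x,y>0$, the convexity of $t\mapsto t^{q-4}$ shows that
\[
\frac{x^{q-3}-y^{q-3}}{x-y}\le(q-3)\,\frac{x^{q-4}+y^{q-4}}2\le(q-3)\,\frac{x^{q-2}+y^{q-2}}{2\,x\,y}\,.
\]
In an eigenbasis of $\Psi$, this gives $[\nabla_i(\Psi^{q-3})\,\nabla_i\Psi]\le(q-3)\,[\Psi^{q-2}a_ia_i]$. Since $q-3<3$, all $a_i$ vanish.
\end{proof}

\section{Point interactions}\label{App:Point}

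Consider finitely many distinct points of $\R^3$, with mutual distances $\ell_\ab$. We also allow several such configurations, with $\ell_\ab=\infty$ between different ones. Given real numbers $a_\al$, let $M_{\al\al}(\ka)=a_\al-\ka$ and $M_\ab(\ka)=e^{-\ka\ell_\ab}/\ell_\ab$ for $\al\ne\beta$. The matrix $(e^{-\ka\ell_\ab})$ is positive definite for $\ka>0$, so $M$ is strictly decreasing.

\begin{lem}\label{Lem:Point}
Assume that $M(\ka_0)\ge0$ for some $\ka_0>0$. Let $\tilde\ka_j\ge\ka_0$ be the point where the $j$-th eigenvalue of $M$ vanishes. Then $\prod_j\tilde\ka_j\le\prod_\al a_\al$, with equality only if $\ell_\ab=\infty$ for all $\al\ne\beta$.
\end{lem}

\begin{proof}
We may assume that there is a single configuration, with at least two points. As in \cite{FI}, consider
\[
H(\ka)=\Tr M(\ka)_+-\sum_\al(a_\al-\ka)_+\ge0\,.
\]
This Lipschitz function vanishes for $\ka\le\ka_0$ and for large $\ka$, and it is positive at $\ka=\max_\al a_\al$.

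For $\tau>0$, the matrix $M(\ka+\tau)+\tau$ is the entrywise product of $M(\ka)$ with $(e^{-\tau\ell_\ab})$, which is positive definite with unit diagonal. Such a product does not increase the trace of the positive part. Hence
\[
\Tr M(\ka+\tau)_+\le\Tr M(\ka)_+-\tau\,\#\{j:\tilde\ka_j>\ka+\tau\}\,.
\]
It follows that $\#\{\tilde\ka_j>\ka\}-\#\{a_\al>\ka\}\le-H'(\ka)$ for a.e.~$\ka$. We divide by $\ka$ and integrate:
\[
\sum_j\log\tilde\ka_j-\sum_\al\log a_\al\le-\int_0^\infty\frac{H(\ka)}{\ka^2}\,d\ka<0\,.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Aubin} T.~Aubin, \emph{Probl\`emes isop\'erim\'etriques et espaces de Sobolev}, J. Differential Geom. 11 (1976), 573--598.
\bibitem{BVV} M.-F.~Bidaut-V\'eron and L.~V\'eron, \emph{Nonlinear elliptic equations on compact Riemannian manifolds and asymptotics of Emden equations}, Invent. Math. 106 (1991), 489--539.
\bibitem{DEL} J.~Dolbeault, M.J.~Esteban and A.~Laptev, \emph{Spectral estimates on the sphere}, arXiv:1301.1210.
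\bibitem{FGL} R.L.~Frank, D.~Gontier and M.~Lewin, \emph{Optimizers for the finite-rank Lieb-Thirring inequality}, arXiv:2109.05984.
\bibitem{FI} R.L.~Frank and P.~Ivanisvili, \emph{The sharp Lieb-Thirring inequality in two dimensions at small exponents}, arXiv:2612.36743.
\bibitem{FL} R.L.~Frank and E.H.~Lieb, \emph{A new, rearrangement-free proof of the sharp Hardy-Littlewood-Sobolev inequality}, Oper. Theory Adv. Appl. 219 (2012), 55--67.
\bibitem{GGM} V.~Glaser, H.~Grosse and A.~Martin, \emph{Bounds on the number of eigenvalues of the Schr\"odinger operator}, Comm. Math. Phys. 59 (1978), 197--212.
\bibitem{HLT} D.~Hundertmark, E.H.~Lieb and L.E.~Thomas, \emph{A sharp bound for an eigenvalue moment of the one-dimensional Schr\"odinger operator}, Adv. Theor. Math. Phys. 2 (1998), 719--731.
\bibitem{Keller} J.B.~Keller, \emph{Lower bounds and isoperimetric inequalities for eigenvalues of the Schr\"odinger equation}, J. Math. Phys. 2 (1961), 262--266.
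\bibitem{LW} A.~Laptev and T.~Weidl, \emph{Sharp Lieb-Thirring inequalities in high dimensions}, Acta Math. 184 (2000), 87--111.
\bibitem{LT} E.H.~Lieb and W.~Thirring, \emph{Inequalities for the moments of the eigenvalues of the Schr\"odinger Hamiltonian and their relation to Sobolev inequalities}, in Studies in Mathematical Physics, Princeton University Press, 1976, 269--303.
\bibitem{Obata} M.~Obata, \emph{The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geom. 6 (1971), 247--258.
\bibitem{OAI} OpenAI, \emph{Sharp one-dimensional Lieb-Thirring constants}, preprint, github.com/openai/math, 2026.
\bibitem{RS} L.~Read and M.R.~Schulz, \emph{The sharp one-dimensional Lieb-Thirring inequality for the sum of eigenvalues}, arXiv:2609.10478.
\bibitem{Schimmer} L.~Schimmer, \emph{The state of the Lieb-Thirring conjecture}, arXiv:2203.06051.
\bibitem{Lift} \emph{Sharp Lieb-Thirring inequalities via compensated dimensional lifting}, preprint, arXiv:2612.37724.
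\bibitem{Talenti} G.~Talenti, \emph{Best constant in Sobolev inequality}, Ann. Mat. Pura Appl. 110 (1976), 353--372.
\end{thebibliography}

\end{document}
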